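\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=15.8cm,top=2.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Scattering matrix, $L^2$-torsion and renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex cocompact hyperbolic $3$-manifolds through the zero energy scattering matrix of their universal covers. When the boundary is incompressible, we prove that the renormalized volume is an $L^2$-torsion. This extends the equality between volume and $L^2$-torsion to infinite volume. For compressible boundary the identity holds up to a constant, with an additional product over the compressible geodesics. We deduce an exact gluing formula for hyperbolic volume and a formula for quasi-Fuchsian renormalized volume in terms of period matrices. We also prove that the square root of the renormalized volume is a distance on Teichm\"uller space.

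\noindent Classification: global analysis, hyperbolic geometry.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The $L^2$-torsion $\rho(M)$ of a closed manifold $M$ is the counterpart of the Ray--Singer torsion on the universal cover. Its analytic definition is due to Lott \cite{Lo} and Mathai \cite{Mat}. Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM} proved that it can be computed from a triangulation. For a closed hyperbolic $3$-manifold, these works give
\begin{equation}\label{closed}
\vol(M)=-6\pi\rho(M).
\end{equation}
L\"uck and Schick \cite{LS} extended \eqref{closed} to finite volume.

Suppose that $M$ is cut along a closed incompressible surface. The complete hyperbolic structures on the pieces have infinite volume, and the $L^2$-cohomology of the pieces is not zero. Both sides of \eqref{closed} then have to be replaced.

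The volume is replaced by the renormalized volume, which depends on a conformal structure on the boundary. Takhtajan and Teo \cite{TT1} related it to the Liouville action, and Krasnov and Schlenker \cite{KS} developed its geometric theory. Schlenker \cite{Sc}, Kojima--McShane \cite{KM} and Brock--Bromberg \cite{BB} used it to compare volumes with distances in Teichm\"uller space. Bridgeman, Brock and Bromberg \cite{BBB} studied its gradient flow and its infimum.

The torsion can be replaced once the cohomology is given a norm. For flat bundles of finite rank, Puchol, Zhang and Zhu \cite{PZZ} studied this situation by stretching a collar of the cutting hypersurface. The gluing of torsions is then governed by the scattering matrices of M\"uller \cite{Mu} at zero energy. These are the reflections $C_1,C_2$ in the spaces of limiting values of harmonic forms on the two pieces, and they enter through the determinant of $2-C_2^{-1}C_1-C_1^{-1}C_2$.

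In this paper we compute the corresponding reflections on the universal cover of a hyperbolic $3$-manifold, and we deduce that the two replacements agree. We turn to precise statements.

Let $N$ be a compact connected oriented $3$-manifold with $\partial N\neq\emptyset$. We assume that its interior has a convex cocompact hyperbolic structure and that $\Gamma=\pi_1N$ is not abelian. Every conformal structure $X$ on $\partial N$ is the conformal boundary of a unique marked convex cocompact structure (see \cite{Mar}). Let $V_R(N,X)$ be its renormalized volume, normalized as in \cite{BBB} (see \S\ref{s31}).

Fix a smooth triangulation of $N$, and let $d^p$ be the differentials of the complex of $\ell^2$-cochains on the universal cover $\widetilde N$. Let $\Det$ be the Fuglede--Kadison determinant, and let $\Det^*$ be the same determinant taken on the orthogonal complement of the kernel. Set
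\begin{equation}\label{rho}
\rho(N)=\sum_p(-1)^p\log\Det^*(d^p).
\end{equation}
The reduced cohomology of this complex is concentrated in degree $1$. Let $H$ be the first reduced $L^2$-cohomology of $\partial\widetilde N$. The $L^2$-norm of a $1$-form on a surface is conformally invariant, so $X$ defines a Hodge metric $g_X$ on $H$. We shall see that the restriction map
\[
r_X:H^1_{(2)}(\widetilde N)\longrightarrow (H,g_X)
\]
is injective. The $L^2$-torsion of $N$, with its cohomology normed by $X$, is
\begin{equation}\label{rhoX}
\rho(N,X)=\rho(N)-\log\Det(r_X).
\end{equation}
Finally, set
\begin{equation}
\ZZ(X)=\prod_c\prod_{k\geqslant1}\big(1-e^{-k\ell(c)}\big).
\end{equation}
Here $c$ runs over the primitive unoriented closed geodesics of the hyperbolic metric of $X$ that are null-homotopic in $N$, and $\ell(c)$ is the length of $c$.

\begin{thm}\label{t1}
If $\partial N$ is incompressible, then for every $X$,
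\begin{equation}\label{e1}
V_R(N,X)=-6\pi\rho(N,X)+3\pi\chi(N)\log2.
\end{equation}
In general, the product $\ZZ(X)$ converges, and there is a constant $\kappa(N)$, independent of $X$, such that
\begin{equation}\label{e1b}
V_R(N,X)=-6\pi\rho(N,X)+3\pi\chi(N)\log2+6\pi\log\ZZ(X)+\kappa(N).
\end{equation}
\end{thm}

The right hand side of \eqref{e1} does not involve the hyperbolic metric of $N$. It is built from a triangulation of $N$ and from Hodge theory on the boundary. We have not computed $\kappa(N)$ for compressible boundary, and we do not treat cusps.

Let $\LL\subseteq H$ be the closure of the image of $r_X$, and let $P_\LL$ be the $g_X$-orthogonal projection onto $\LL$. By analogy with \cite[\S2.3]{PZZ}, we call $\LL$ the space of limiting values and
\[
C=2P_\LL-1
\]
the scattering matrix of $(N,X)$.

Let $M=N_1\cup_SN_2$ be a closed oriented hyperbolic $3$-manifold, where $S=\partial N_1=\partial N_2$ is incompressible. We allow $S$ and $N_j$ to be disconnected, and we add all invariants over components. A non-separating surface is covered by taking for $N_2$ a collar of it. A conformal structure $X$ on $S$ gives two scattering matrices $C_1,C_2$, which act on the $L^2$-cohomology of the preimage of $S$ in $\widetilde M$. Set $C_{12}=C_2^{-1}C_1$.

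\begin{thm}\label{t2}
For every conformal structure $X$ on $S$,
\begin{equation}\label{e2}
\vol(M)=V_R(N_1,X)+V_R(N_2,X)+\frac{3\pi}{2}\log\Det\big(2-C_{12}-C_{12}^{-1}\big).
\end{equation}
\end{thm}

Now let $S$ be a closed connected oriented surface of genus at least $2$. For $X,Y$ in its Teichm\"uller space $\mathcal T(S)$, let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $(X,Y)$. Let $A$ be the positive operator on $H^1_{(2)}(\widetilde S)$ with $g_Y=g_X(A\,\cdot,\cdot)$. Let $S_i\to S$ be a tower of finite normal covers of degrees $n_i$, with $\bigcap_i\pi_1S_i=\{1\}$. Let $\tau_i,\tau_i'$ be the period matrices of the lifts of $X,Y$ to $S_i$, in a common symplectic basis.

\begin{thm}\label{t3}
The following identities hold:
\begin{equation}\label{e3}
V_R(X,Y)=3\pi\log\Det\Big(\frac{1+A}{2}\Big)
=\lim_{i\to\infty}\frac{3\pi}{n_i}\log\frac{|\det(\tau_i-\overline{\tau_i'})|^2}{\det(2\im\tau_i)\det(2\im\tau_i')}.
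\end{equation}
\end{thm}

The function $V_R(X,Y)$ is known not to be a distance (see Masai \cite{Mas}, who derives a distance from it by means of horofunctions). Let $d_\WP$ be the Weil--Petersson distance, where the norm of a harmonic Beltrami differential is its $L^2$-norm for the metric of curvature $-1$.

\begin{thm}\label{t4}
The function $\sqrt{V_R(X,Y)}$ is a distance on $\mathcal T(S)$. Moreover,
\begin{equation}\label{e4}
V_R(X,Y)\leqslant3\pi|\chi(S)|\log\cosh\frac{d_\WP(X,Y)}{\sqrt{6\pi|\chi(S)|}}\leqslant\frac14\,d_\WP(X,Y)^2,
\end{equation}
and the constant $\frac14$ is optimal. The mapping torus $M_\psi$ of a pseudo-Anosov map $\psi$ satisfies
\begin{equation}\label{e4b}
\vol(M_\psi)\leqslant\sqrt{3\pi|\chi(S)|/2}\;\inf_Xd_\WP(X,\psi X).
\end{equation}
\end{thm}

At large distance, \eqref{e4} improves the bound of \cite{Sc} by a factor $\sqrt3$. In the same way, \eqref{e4b} improves the bound of \cite{BB}.

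The closest earlier result is a theorem of Takhtajan and Teo \cite{TT2}. For a Weil--Petersson quasicircle, it expresses the universal Liouville action as a Fredholm determinant of the Grunsky operator. This action was identified with a renormalized volume in \cite{BBVW}. The limit set of a cocompact surface group is in the Weil--Petersson class only if it is round, and the first identity in \eqref{e3} is a von Neumann analogue of their formula. The second identity is in the spirit of the theorems of Kazhdan and Rhodes \cite{Rh} on canonical metrics in towers. Finite rank relations between the Liouville action and determinants of Laplacians were obtained by McIntyre and Takhtajan \cite{MT}. The triangle inequality in Theorem \ref{t4} follows from \eqref{e3} by an argument that Sra \cite{Sr} gave for matrices.

The proof of Theorem \ref{t1} has three steps. First we show that the limiting values, which are defined topologically, are the differentials of functions of finite Dirichlet energy on the sphere at infinity. The scattering matrix is then the Beurling transform, and its kernel on the diagonal is a Schwarzian derivative. Next, this shows that the two sides of \eqref{e1b} have the same variation. Finally, we find the constant by gluing $N$ to an acylindrical manifold and computing a determinant on the Bass--Serre tree.

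The plan of the paper is the following. In \S\ref{s1} we collect facts on $L^2$-torsion and write down the Mayer--Vietoris formula. In \S\ref{s2} we compute the scattering matrix. In \S\ref{s3} we prove \eqref{e1b} and Theorem \ref{t3}. In \S\ref{s4} we prove \eqref{e1} and Theorem \ref{t2}. In \S\ref{s5} we prove Theorem \ref{t4}. Two lemmas on operators are placed in the appendix.

\medskip
\noindent\textbf{Notations.}
All $L^2$-cohomology is reduced and has complex coefficients. We write $\dim$ and $\Tr$ for the von Neumann dimension and trace, and $\tr$ for the ordinary trace. Operators between Hilbert modules are bounded and equivariant. The Schwarzian derivative of $f$ is $\mathcal Sf$. For a quadratic differential $\phi\,dz^2$ and a Beltrami differential $\mu\,d\bar z/dz$, we write $\int\phi\mu$ for the integral of $\phi\mu\,dx\,dy$.

\section{$L^2$-torsion and Hodge metrics}\label{s1}

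This section contains preliminary material. In \S\ref{s11} we recall the properties of determinants and compare two Hodge metrics. In \S\ref{s12} we apply the Mayer--Vietoris sequence.

\subsection{Determinants and Hodge metrics}\label{s11}

For an operator $T$ on a Hilbert module of finite dimension $d$, we have $\Det T=\exp(\frac12\Tr\log T^*T)$. This is understood to be $0$ if $T$ has a kernel. The determinant is multiplicative on injective operators with dense image, obeys the usual rule for block triangular operators of this kind, and is unchanged by induction to a larger group \cite[Theorem 3.14]{Lu}. It is the infimum over $\varepsilon>0$ of $\Det(T^*T+\varepsilon)^{1/2}$, hence it is upper semicontinuous in norm. Jensen's inequality gives
\begin{equation}\label{jensen}
\Det T\leqslant\big(d^{-1}\Tr T^*T\big)^{d/2}.
\end{equation}
All our groups are residually finite. Therefore all our cochain complexes are of determinant class, i.e., the numbers $\Det^*(d^p)$ are positive \cite[Chapter 13]{Lu}.

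Let $S$ be a closed oriented surface whose components have genus at least $2$, and set $m=|\chi(S)|/2$. Consider a regular cover of $S$, possibly disconnected, without compact components. Its first $L^2$-cohomology $H$ has dimension $2m$. We identify the de Rham and simplicial versions of $H$ by integration \cite{Do}. The space $H$ carries the Hermitian form
\[
h(\alpha,\beta)=i\int\alpha\wedge\bar\beta .
\]
A conformal structure $X$ gives a splitting $H=H_X^+\oplus H_X^-$ into holomorphic and antiholomorphic $L^2$-forms. Both summands have dimension $m$. If $J_X$ is the operator equal to $\pm1$ on $H^\pm_X$, then $g_X=h(J_X\cdot,\cdot)$. Reversing the orientation exchanges $H_X^+$ and $H_X^-$ and preserves $g_X$.

All the metrics $g_X$ are equivalent. We have $g_Y=g_X(A\,\cdot,\cdot)$ with $A=J_XJ_Y$. Since $J_YAJ_Y=A^{-1}$, we have $\Det A=1$. Set
\begin{equation}\label{D}
D(X,Y)=\Det\Big(\frac{1+A}{2}\Big)=\exp\Tr\log\cosh\Big(\frac12\log A\Big).
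\end{equation}
This number is symmetric in $X$ and $Y$.

\begin{lemma}\label{hodge}
The space $H_Y^\pm$ is the graph of an operator $H_X^\pm\to H_X^\mp$ of norm less than $1$. The projection $(H_Y^\pm,g_Y)\to(H_X^\pm,g_X)$ has determinant $D(X,Y)^{1/2}$.
\end{lemma}

\begin{proof}
We treat the sign $+$. Let $x\in H_Y^+$, and let $x^\pm$ be its components in $H_X^\pm$. Then
\[
\|x^+\|_X^2-\|x^-\|_X^2=g_Y(x,x),\qquad\|x^+\|_X^2+\|x^-\|_X^2=g_Y(A^{-1}x,x).
\]
Hence $x\mapsto x^+$ is bounded below, and it is invertible because the dimensions agree. The same identities show that $\|x^-\|_X\leqslant c\|x^+\|_X$ with $c<1$.

Since $J_Yx=x$, we have $g_Y(A^{-1}x,x)=g_Y(Ax,x)$. Thus $\|x^+\|_X^2=g_Y(Bx,x)$, where $B=\frac14(2+A+A^{-1})$. The operator $B$ commutes with $J_Y$ and with complex conjugation. So its restrictions to $H_Y^+$ and $H_Y^-$ both have determinant $(\Det B)^{1/2}=D(X,Y)$. Lemma \ref{hodge} is proved.
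\end{proof}

\subsection{The Mayer--Vietoris formula}\label{s12}

For $N$ as in the introduction, the $L^2$-Betti numbers of $\widetilde N$ vanish outside degree $1$, and
\begin{equation}\label{betti}
\dim H^1_{(2)}(\widetilde N)=-\chi(N)=\tfrac12|\chi(\partial N)|
\end{equation}
by Lott and L\"uck \cite[Theorem 0.1]{LL}. The cohomology sequence of the pair $(N,\partial N)$ is of determinant class \cite[Theorem 3.35(1)]{Lu}. Together with the injectivity of $r_X$ (Theorem \ref{lim} below), this shows that \eqref{rhoX} is finite. We abbreviate the right hand side of \eqref{e1} as
\[
\VV(N,X)=-6\pi\rho(N,X)+3\pi\chi(N)\log2 .
\]
The subspace $\LL$ does not depend on $X$. If $g_{X'}=g_X(A_\LL\cdot,\cdot)$ on $\LL$, then
\begin{equation}\label{change}
\VV(N,X')-\VV(N,X)=3\pi\log\Det A_\LL .
\end{equation}

Let $M=N_1\cup_SN_2$ be as in Theorem \ref{t2}, with triangulations that agree on $S$. We induce all modules to $\pi_1M$. Then the spaces of limiting values $\LL_1,\LL_2$ lie in the same module $H$, which has dimension $2m=|\chi(S)|$.

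\begin{prop}\label{mv}
Let $X_1,X_2$ be conformal structures on $S$, and let
\[
s:(\LL_1,g_{X_1})\oplus(\LL_2,g_{X_2})\longrightarrow(H,g_{X_1})
\]
be the addition map. Then
\begin{equation}\label{emv}
\vol(M)=\VV(N_1,X_1)+\VV(N_2,X_2)+6\pi\log\big(2^m\Det s\big).
\end{equation}
\end{prop}

\begin{proof}
Consider the exact sequences of $\ell^2$-cochains
\[
0\to C^p(M)\to C^p(N_1)\oplus C^p(N_2)\to C^p(S)\to0 .
\]
Both maps have $\Det^*=2^{k/2}$, where $k$ is the number of $p$-simplices of $S$. So these sequences have no torsion. Since $\widetilde M$ is $L^2$-acyclic, the cohomology sequence reduces to the difference $\iota$ of the two restriction maps in degree $1$, which is injective with dense image. The sum formula \cite[Theorem 3.35(1)]{Lu} reads
\[
\rho(M)=\rho(N_1)+\rho(N_2)-\rho(S)-\log\Det\iota,
\]
where all the norms are simplicial.

Let $I$ be the identity of $H$, from the simplicial norm to $g_{X_1}$. By \cite{BFKM} (see \cite[Theorem 3.149]{Lu}), the number $\rho(S)-\log\Det I$ is the analytic $L^2$-torsion of $S$. This vanishes because $S$ is oriented and has even dimension. Up to a sign on the second summand, $I\iota$ is the composition of $r_{X_1}\oplus r_{X_2}$ with $s$. Hence
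\[
\rho(M)=\rho(N_1,X_1)+\rho(N_2,X_2)-\log\Det s .
\]
We multiply by $-6\pi$ and use \eqref{closed} and $\chi(N_j)=-m$. This gives Proposition \ref{mv}.
\end{proof}

\section{Domains of discontinuity and scattering matrix}\label{s2}

In \S\ref{s21} we describe the limiting values by means of the sphere at infinity. In \S\ref{s22} we compute the diagonal blocks of the scattering matrix. In \S\ref{s23} we compute its kernel on the diagonal.

\subsection{Limiting values}\label{s21}

Fix $N$ and $X$, and realize $\Gamma$ as the corresponding Kleinian group. Let $\Lambda\subset S^2$ be its limit set and $\Omega=S^2\setminus\Lambda$. We identify $\widetilde N$ with $\HH^3\cup\Omega$, so that $\Omega/\Gamma=X$. The set $\Lambda$ has measure zero \cite{Ah}.

Let $W$ be the Hilbert space of functions on $S^2$ with gradient in $L^2$, modulo constants, with the norm $\|dF\|$. Let $W_0$ be the closure of $C_c^\infty(\Omega)$ in $W$. Its orthogonal complement $W_1$ consists of the functions that are harmonic on $\Omega$.

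The maps $\sqrt2\,\partial$ and $\sqrt2\,\bar\partial$ are unitary from $W$ onto the spaces of $L^2$-forms of types $(1,0)$ and $(0,1)$ on $S^2$. Hence
\[
U=\bar\partial\,\partial^{-1}
\]
is unitary. It is the inverse of the Beurling transform.

\begin{thm}\label{lim}
The map $r_X$ is injective, $U$ maps $H_X^+$ onto $H_X^-$, and
\begin{equation}\label{elim}
\LL=\big\{dF|_\Omega:F\in W_1\big\}=\big\{\alpha+U\alpha:\alpha\in H_X^+\big\}.
\end{equation}
In other words, $C$ is equal to $U$ on $H_X^+$ and to $U^{-1}$ on $H_X^-$.
\end{thm}

\begin{proof}
Since $\Lambda$ has measure zero, $L^2$-forms on $\Omega$ and on $S^2$ are the same. A form of type $(1,0)$ is orthogonal to $\partial W_0$ if and only if it is holomorphic on $\Omega$. Thus $\partial W_1=H_X^+$, and similarly $\bar\partial W_1=H_X^-$. This proves the assertion on $U$, which is a form of the classical unitarity of Grunsky operators (see \cite{Po}). It also proves the second equality in \eqref{elim}. We denote the space in that equality by $\LL'$. It is closed and has dimension $\frac12|\chi(\partial N)|$.

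We claim that $\LL'\subseteq\LL$. The map $W\to H$ sending $F$ to the class of $dF|_\Omega$ is continuous and has image $\LL'$. So it is enough to consider a function $F$ that is smooth on $S^2$. We use the ball model and extend $F$ smoothly to the closed ball.

Let $E\subset\widetilde N$ be a finite union of simplices whose translates cover $\widetilde N$. Choose $x_0\in\Omega$ and set $\varepsilon_\gamma=|\gamma'(x_0)|$ for $\gamma\in\Gamma$. The poles of the M\"obius transformations $\gamma$ lie outside the closed ball and accumulate only on $\Lambda$. Therefore the Euclidean derivatives of $\gamma$ of any fixed positive order are $O(\varepsilon_\gamma)$ on $E$, and $|\gamma'|$ is comparable to $\varepsilon_\gamma$ near $x_0$. A small disc in $S^2$ around $x_0$ has disjoint translates. Adding their areas, we get
\[
\sum_{\gamma\in\Gamma}\varepsilon_\gamma^2<\infty .
\]
It follows that the integrals of $dF$ over the edges of $\widetilde N$ form an $\ell^2$-cocycle. It also follows that $dF|_\Omega$ and all its derivatives are in $L^2$ for a $\Gamma$-invariant metric. The restriction of this cocycle to $\Omega$ therefore represents the class of $dF|_\Omega$. The claim follows.

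By \eqref{betti}, the source of $r_X$ has the same dimension as $\LL'$. Hence $\LL=\LL'$ and $r_X$ is injective. Theorem \ref{lim} is proved.
\end{proof}

\subsection{Diagonal blocks}\label{s22}

The space $H$ is the Hilbert sum of the cohomologies of the components of $\Omega$. Let $\Omega_0$ be a component. The corresponding diagonal block of $U$ extends a holomorphic $L^2$-form on $\Omega_0$ by zero, applies $\bar\partial\,\partial^{-1}$, and restricts the result to $\Omega_0$. Thus it depends only on the open set $\Omega_0\subset S^2$, and not on $\Gamma$. We denote it by $U_{\Omega_0}$.

\begin{prop}\label{block}
Let $\Omega_0$ be the component lying over $X$ of the domain of discontinuity of a quasi-Fuchsian group with conformal boundary $(X,Y)$. Orient the underlying surface as the boundary component $X$. Then the graph of $U_{\Omega_0}:H_X^+\to H_X^-$ is $H_Y^+$.
\end{prop}

\begin{proof}
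Here $N=S\times[0,1]$. Write $H=H^1_{(2)}(\widetilde S)$. Then $\LL$ is the diagonal in $H\oplus H$. The two boundary components have opposite orientations, so the holomorphic forms on $\Omega$ make up $H_X^+\oplus H_Y^-$.

Let $x\in H_Y^+$, with components $x^\pm\in H_X^\pm$. The holomorphic part of $(x,x)\in\LL$ is $(x^+,0)$. By Theorem \ref{lim}, $U_{\Omega_0}x^+=x^-$. By Lemma \ref{hodge}, every element of $H_X^+$ occurs as $x^+$. Proposition \ref{block} follows.
\end{proof}

If $\partial N$ is incompressible, every component of $\Omega$ is of this kind, and $Y$ is the value of Thurston's skinning map. So the skinning map amounts to taking the diagonal blocks of the scattering matrix.

\subsection{The kernel on the diagonal}\label{s23}

We normalize $\infty\in\Lambda$. Let $f:\mathbb D\to\Omega_0$ be a holomorphic universal covering of a component of $\Omega$, and let $G_0$ be its deck group. It is a normal subgroup of the Fuchsian group $G$ of the corresponding component of $X$, and $G/G_0$ is the stabilizer of $\Omega_0$ in $\Gamma$.

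The group $G/G_0$ is not trivial or infinite cyclic, because such covers of a surface of genus at least $2$ are not planar. So it is not amenable. By Brooks \cite{Br}, the Laplacian of the hyperbolic surface $\Omega_0$ has a spectral gap. By Sullivan \cite{Su}, the exponent of convergence of $G_0$ is then less than $1$. In particular the series
\[
\Theta(z)=\sum_{\gamma\in G_0\setminus\{1\}}\frac{\gamma'(z)}{(\gamma z-z)^2}
\]
converges absolutely and locally uniformly. Both $\Theta$ and $\mathcal Sf$ define holomorphic quadratic differentials on $X$. If $\partial N$ is incompressible, then $\Theta=0$.

\begin{prop}\label{diag}
Let $(\alpha_k)$ be an orthonormal basis of the Hilbert space $(\LL,g_X)$, and write $f^*\alpha_k=a_k\,dz+b_k\,d\bar z$. Then
\begin{equation}\label{ediag}
\sum_ka_k\overline{b_k}=-\frac1{24\pi}\big(\mathcal Sf-6\Theta\big).
\end{equation}
\end{prop}

\begin{proof}
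By Theorem \ref{lim}, $\alpha_k=dF_k$ for an orthonormal basis $(F_k)$ of $W_1$. Let $\mathcal G$ be the Green function of $\Omega_0$, with singularity $-\log|z-w|$. Let $\varphi\in C_c^\infty(\Omega_0)$ have integral zero. The squared norm of the linear form $F\mapsto\int F\varphi$ is given on $W$ by the kernel $-\frac1{2\pi}\log|z-w|$, and on $W_0$ by the kernel $\frac1{2\pi}\mathcal G$. Subtracting, we obtain
\[
\sum_k\Big|\int F_k\varphi\Big|^2=-\frac1{2\pi}\iint\big(\log|z-w|+\mathcal G(z,w)\big)\varphi(z)\overline{\varphi(w)} .
\]
We polarize this identity and apply it to derivatives of test functions. This gives
\begin{equation}\label{cov}
\sum_k\partial_zF_k(z)\,\partial_w\overline{F_k}(w)=-\frac1{2\pi}\,\partial_z\partial_w\big(\log|z-w|+\mathcal G(z,w)\big).
\end{equation}
The series converges locally uniformly by Bessel's inequality in the Bergman space of $\Omega_0$. So \eqref{cov} holds pointwise.

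The Green function is the sum over $G_0$ of the Green function of the disc:
\[
\mathcal G\big(f(z),f(w)\big)=\sum_{\gamma\in G_0}\log\Big|\frac{1-\bar w\,\gamma z}{\gamma z-w}\Big| .
\]
After pulling back by $f$, identity \eqref{cov} becomes
\[
\sum_ka_k(z)\overline{b_k(w)}=-\frac1{4\pi}\bigg(\frac{f'(z)f'(w)}{(f(z)-f(w))^2}-\frac1{(z-w)^2}-\sum_{\gamma\neq1}\frac{\gamma'(z)}{(\gamma z-w)^2}\bigg).
\]
As $w\to z$, the difference of the first two terms in the bracket tends to $\frac16\mathcal Sf(z)$. Proposition \ref{diag} is proved.
\end{proof}

\section{Variation of the torsion}\label{s3}

In \S\ref{s31} we list what we need about renormalized volume. In \S\ref{s32} we compute the variation of $\rho(N,X)$ and obtain \eqref{e1b}. In \S\ref{s33} we specialize to quasi-Fuchsian manifolds.

\subsection{Renormalized volume}\label{s31}

We use the following facts from \cite{TT1,KS}, in the normalization of \cite[\S3]{BBB}.
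\begin{itemize}
\item[(V1)] The hyperbolic metric of $X$ determines a foliation of each end, near infinity, by equidistant surfaces. The renormalized volume is the volume of the compact region bounded by one leaf in each end, plus a sum of terms, each of which depends only on one end and on the chosen leaf.
\item[(V2)] The renormalized volume of a Fuchsian manifold $S\times\mathbb R$ is zero.
\item[(V3)] The function $V_R(N,\cdot)$ is smooth. Its derivative at $X$ in the direction of a Beltrami differential $\mu$ is $\re\int_X\mathcal Sf\,\mu$.
\end{itemize}

\subsection{The first variation}\label{s32}

Let $X_t$ be a smooth path of smooth conformal structures on $\partial N$. Let $X=X_0$, and let $t\mu+O(t^2)$ be the Beltrami differential of $X_t$ with respect to $X$.

\begin{prop}\label{var}
We have
\begin{equation}\label{evar}
\frac{d}{dt}\Big|_{t=0}\VV(N,X_t)=\re\int_X(\mathcal Sf-6\Theta)\,\mu .
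\end{equation}
\end{prop}

\begin{proof}
Let $\alpha=a\,dz+b\,d\bar z$ be an $L^2$-form on $\Omega$. Up to order $t^2$, its components in the coframe $dz+t\mu\,d\bar z$, $d\bar z+t\bar\mu\,dz$ are $a-t\bar\mu b$ and $b-t\mu a$. Since $\|\alpha\|_X^2=2\int(|a|^2+|b|^2)\,dx\,dy$, we get
\begin{equation}\label{energy}
\|\alpha\|^2_{X_t}=\|\alpha\|^2_X-8t\re\int_\Omega a\bar b\,\mu+O(t^2)\|\alpha\|_X^2 .
\end{equation}
The Hodge norm of a class is the minimum of the norms of its representatives. At $t=0$ the harmonic forms are orthogonal to the exact forms. So, if $\alpha$ is harmonic for $X$, minimizing over its class changes \eqref{energy} only by $O(t^2)\|\alpha\|_X^2$.

By \eqref{change}, the derivative of $\VV$ is therefore $3\pi$ times the von Neumann trace, on $\LL$, of the Hermitian form $-8\re\int a\bar b\,\mu$. This form is given by a multiplication operator. Its trace is obtained by summing the integrand over an orthonormal basis of $\LL$ and integrating over a fundamental domain. The derivative is thus
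\[
-24\pi\re\int_X\Big(\sum_ka_k\overline{b_k}\Big)\mu .
\]
Now Proposition \ref{var} follows from \eqref{ediag}.
\end{proof}

\begin{lemma}\label{zeta}
The product $\ZZ(X)$ converges, and
\begin{equation}\label{ezeta}
\frac{d}{dt}\Big|_{t=0}\log\ZZ(X_t)=\frac1\pi\re\int_X\Theta\,\mu .
\end{equation}
\end{lemma}

\begin{proof}
We work on one component of $X$, with the notation of \S\ref{s23}. Since $G/G_0$ has no torsion, the nontrivial $G$-conjugacy classes in $G_0$ are the powers $c^n$, $n\neq0$, of the geodesics $c$ in the product. Since $G_0$ is normal and $X$ is compact, each $c$ has a representative in $G_0$ that moves the origin by at most $\ell(c)+O(1)$. Hence the number of $c$ with $\ell(c)\leqslant T$ is $O(e^{\delta T})$ for some $\delta<1$. The logarithmic derivatives of the lengths along $X_t$ are uniformly bounded. So the series for $\log\ZZ(X_t)$ and its termwise derivative converge uniformly near $t=0$.

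Represent $c$ by $z\mapsto e^\ell z$ on the upper half plane. The term of $\Theta$ indexed by $c^n$ is $\big(4z^2\sinh^2(n\ell/2)\big)^{-1}$. Gardiner's formula \cite{Ga} says that $\dot\ell=\frac2\pi\re\int z^{-2}\mu$, where the integral is over the quotient annulus. Unfolding the integral of $\Theta\mu$, we find
\[
\re\int_X\Theta\,\mu=\pi\sum_c\dot\ell(c)\sum_{n\geqslant1}\frac1{4\sinh^2(n\ell(c)/2)} .
\]
The inner sum equals $\sum_{n,k\geqslant1}ke^{-nk\ell}$, which is the derivative in $\ell$ of $\sum_{k\geqslant1}\log(1-e^{-k\ell})$. Lemma \ref{zeta} is proved.
\end{proof}

By (V3), \eqref{evar} and \eqref{ezeta}, the function
\begin{equation}\label{kappa}
\kappa(N)=V_R(N,X)-\VV(N,X)-6\pi\log\ZZ(X)
\end{equation}
has zero derivative along every smooth path of conformal structures. This proves \eqref{e1b}. In \S\ref{s4} we regard $\kappa(N)$ as attached to $N$ together with its triangulation.

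\begin{rem}
The coefficient of $t$ in \eqref{energy} is at most $2\|\mu\|_\infty\|\alpha\|_X^2$ in absolute value, and $\dim\LL=\frac12|\chi(\partial N)|$. Hence $V_R-6\pi\log\ZZ$ is $3\pi|\chi(\partial N)|$-Lipschitz for the Teichm\"uller metric, also when $\partial N$ is compressible. For incompressible boundary this is the bound that is deduced from Nehari's theorem in \cite{KM}.
\end{rem}

\subsection{Quasi-Fuchsian manifolds and a proof of Theorem \ref{t3}}\label{s33}

Let $N=S\times[0,1]$. The space $\LL$ is the diagonal copy of $H=H^1_{(2)}(\widetilde S)$, and its metric is $g_X+g_Y$. We compare the boundary structures $(X,Y)$ and $(X,X)$. By \eqref{change}, \eqref{e1b} and (V2),
\begin{equation}\label{qf}
V_R(X,Y)=3\pi\log D(X,Y).
\end{equation}
This is the first identity in \eqref{e3}.

Let $A_i=J_XJ_Y$ act on $H^1(S_i,\C)$. The proof of Lemma \ref{hodge} applies in finite dimension. It shows that $\det\frac12(1+A_i)$ is the squared modulus of the determinant of the projection $H_Y^+\to H_X^+$. By Riemann's bilinear relations, this is the quotient of determinants in \eqref{e3}. The spectra of $A$ and of all the $A_i$ lie in one compact subset of $(0,\infty)$, since a bi-Lipschitz equivalence lifts to every cover. So it remains to show that
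\begin{equation}\label{mom}
n_i^{-1}\tr A_i^k\longrightarrow\Tr A^k\qquad\text{for all }k\geqslant0 .
\end{equation}

For $k=0$, this follows from $b_1(S_i)=n_i|\chi(S)|+2$. Let $k\geqslant1$. Let $P_X,P_Y$ be the harmonic projections on $L^2$-forms of degree $1$, and let $\Delta_X,\Delta_Y$ be the Hodge Laplacians of the hyperbolic metrics. The traces in \eqref{mom} are those of
\[
\big(-*_XP_X*_YP_Y\big)^k
\]
on $S_i$ and on $\widetilde S$. Replace $P_X$ and $P_Y$ by $e^{-t\Delta_X}$ and $e^{-t\Delta_Y}$. The resulting operator on $\widetilde S$ has a kernel that decays faster than any exponential. The injectivity radius of $S_i$ tends to infinity, so for fixed $t$ the normalized traces converge.

The normalized trace norm of $e^{-t\Delta_X}-P_X$ on $S_i$ is $n_i^{-1}\big(\tr e^{-t\Delta_X}-b_1(S_i)\big)$. As $i\to\infty$ it tends to $\Tr(e^{-t\Delta_X}-P_X)$, and this tends to $0$ as $t\to\infty$. The same holds for $Y$. All the other factors are uniformly bounded, so \eqref{mom} follows. Theorem \ref{t3} is proved.\qed

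\section{Gluing}\label{s4}

In \S\ref{s41} we prove that the constants $\kappa$ of two complementary pieces are opposite. In \S\ref{s42} we deduce Theorems \ref{t1} and \ref{t2}. All boundaries in this section are incompressible, so that $\ZZ=1$.

\subsection{A determinant on the Bass--Serre tree}\label{s41}

Let $M=N_1\cup_SN_2$ be as in \S\ref{s12}, and orient $S$ as the boundary of $N_1$. Let $M_j$ be the disjoint union of the covers of $M$ associated with the components of $N_j$. Let $Q$ be the disjoint union of the covers associated with the components of $S$.

\begin{prop}\label{opp}
If the components of $M_1$, $M_2$ and $Q$ are convex cocompact, then
\[
\kappa(N_1)+\kappa(N_2)=0 .
\]
\end{prop}

\begin{proof}
We compute $\vol(M)$ in two ways.

\noindent\textbf{Step 1.} The geometric side.

The lift of $S$ cuts $Q$ into two parts $Q_1$ and $Q_2$, where $Q_j$ lies on the side of $N_j$. From the tree structure of $\widetilde M$, we have isometric decompositions
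\[
M=N_1\cup N_2,\qquad Q=Q_1\cup Q_2,\qquad M_1=N_1\cup Q_2,\qquad M_2=Q_1\cup N_2 .
\]
Let $X_j$ be the conformal boundary of $M_j$, viewed as a conformal structure on $S$. Then $Q$ is quasi-Fuchsian, with conformal boundary $(X_1,X_2)$. The ends of $Q$ are those of $M_1\sqcup M_2$, and their contributions in (V1) cancel. Using \eqref{qf} for each component of $Q$, we get
\begin{equation}\label{geo}
\vol(M)=V_R(N_1,X_1)+V_R(N_2,X_2)-3\pi\log D,\qquad D=D(X_1,X_2).
\end{equation}

\noindent\textbf{Step 2.} The spaces $\LL_j$ as graphs.

Let $\mathcal B$ be the Bass--Serre tree of the decomposition. Its edges $e$ are the components of the preimage of $S$ in $\widetilde M$, and its vertices have two types, according to $j$. We have $H=\bigoplus_eH_e$. By Theorem \ref{lim}, the spaces $\LL_1$ and $\LL_2$ are the graphs of unitary operators
\[
U_1:H^+_{X_1}\to H^-_{X_1},\qquad U_2:H^-_{X_2}\to H^+_{X_2}.
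\]
The block of $U_j$ between two edges vanishes unless they share a vertex of type $j$. Let $Z_j$ be the block diagonal part of $U_j$. Set
\[
E=(H^+_{X_2},g_{X_2}),\qquad F=(H^-_{X_1},g_{X_1}).
\]
By Step 1, a component of the domain of discontinuity of $M_j$ is also the component over $X_j$ for the corresponding quasi-Fuchsian group. So Proposition \ref{block} shows that the graph of $Z_1$ is $E$ and the graph of $Z_2$ is $F$. By Lemma \ref{hodge}, $\|Z_j\|<1$.

Let $p_1:E\to H^+_{X_1}$ and $p_2:F\to H^-_{X_2}$ be the projections of Lemma \ref{hodge}. Set
\[
K_1=(U_1-Z_1)p_1:E\to F,\qquad K_2=(U_2-Z_2)p_2:F\to E .
\]
For $x\in E$ we have $x+K_1x=p_1x+U_1p_1x$. Hence $x\mapsto x+K_1x$ is an isomorphism $j_1:E\to(\LL_1,g_{X_1})$, and $\Det j_1=2^{m/2}D^{1/2}$. Likewise $y\mapsto y+K_2y$ is an isomorphism $j_2:F\to(\LL_2,g_{X_2})$ with the same determinant.

The addition map $b:E\oplus F\to(H,g_{X_1})$ is triangular, with diagonal blocks $p_1$ and $1$. So it is invertible and $\Det b=D^{1/2}$. We have
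\[
s\circ(j_1\oplus j_2)=b\circ(1+K),\qquad K=\begin{pmatrix}0&K_2\\K_1&0\end{pmatrix},
\]
where $s$ is the map of Proposition \ref{mv}. Therefore
\begin{equation}\label{dets}
2^m\Det s=D^{-1/2}\Det(1+K).
\end{equation}

\noindent\textbf{Step 3.} We show that $\Det(1+K)=1$.

We verify the two hypotheses of Lemma \ref{app1}. First,
\begin{equation}\label{tr0}
\Tr K^n=0\qquad\text{for }n\geqslant1 .
\end{equation}
Indeed, $K_j$ only connects \emph{distinct} edges that share a vertex of type $j$. So an alternating product of $K_1$ and $K_2$ moves along paths without backtracking in $\mathcal B$. Such a path never returns to its first edge, and all the diagonal blocks of $K^n$ vanish. (This is the vanishing of alternating centered products on which subordination in free probability is based, cf.\ \cite{Vo}.)

Next, let $0\leqslant t<1$, $x\in E$ and $y\in F$. Set $v=x+tK_1x$ and $w=y+tK_2y$. The vector $v$ lies in the graph of $(1-t)Z_1+tU_1$, an operator of norm at most $1-(1-t)(1-\|Z_1\|)$. The analogous statement holds for $w$. Hence there is $c>0$, independent of $t$, such that
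\[
h(v,v)\geqslant c(1-t)\|v\|^2,\qquad h(w,w)\leqslant-c(1-t)\|w\|^2 .
\]
Since $\re h(v+w,v-w)=h(v,v)-h(w,w)$, it follows that
\[
\|v+w\|\geqslant c'(1-t)\big(\|v\|+\|w\|\big).
\]
As $b$ is invertible, the norms of $x$ and $y$ are bounded by constant multiples of those of $v$ and $w$. Also $v+w=b(1+tK)(x,y)$. Thus $1+tK$ is bounded below by $c''(1-t)$. Lemma \ref{app1} now gives $\Det(1+K)=1$.

\noindent\textbf{Step 4.} Conclusion.

By \eqref{emv}, \eqref{dets} and Step 3,
\[
\vol(M)=\VV(N_1,X_1)+\VV(N_2,X_2)-3\pi\log D .
\]
Subtracting this from \eqref{geo} proves Proposition \ref{opp}.
\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s42}

\begin{proof}[Proof of Theorem \ref{t1}]
In view of \eqref{e1b}, we have to show that $\kappa(N)=0$ when $\partial N$ is incompressible.

First let $N'$ be a compact hyperbolic manifold with totally geodesic boundary, with any smooth triangulation. Its double satisfies the hypothesis of Proposition \ref{opp}. The two halves have the same constant, since no term in \eqref{kappa} depends on the orientation. Hence $\kappa(N')=0$.

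For every $g\geqslant2$, there is such a manifold that is orientable and has connected boundary of genus $g$ \cite{FMP}. Glue one of them to each boundary component of $N$, and extend the triangulation of $N$ over them. We obtain a closed Haken manifold $M$. It is atoroidal, because all the pieces are atoroidal and the new pieces are acylindrical. By Thurston's theorem (see \cite{Ka}), $M$ is hyperbolic.

By Bonahon's tameness theorem \cite{Bo} and the covering theorem \cite{Ca}, the group of a piece or of a component of $\partial N$ is either convex cocompact or a virtual fiber group. In the second case, some component of $\partial N$ would be an embedded virtual fiber. Its complement would then consist of interval bundles. This is impossible, because it bounds an acylindrical piece. So Proposition \ref{opp} applies, and $\kappa(N)=0$. Theorem \ref{t1} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
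The components of $N_j$ are irreducible and atoroidal, with incompressible boundary of genus at least $2$. So they have convex cocompact structures, and Theorem \ref{t1} applies to them. We use \eqref{emv} with $X_1=X_2=X$.

By Theorem \ref{lim}, $\LL_j$ is the graph of a unitary operator $T_j:H_X^+\to H_X^-$. In the corresponding isometric coordinates,
\[
s=\frac1{\sqrt2}\begin{pmatrix}1&1\\T_1&T_2\end{pmatrix},\qquad C_j=\begin{pmatrix}0&T_j^*\\T_j&0\end{pmatrix}.
\]
Hence $2^m\Det s=\Det(T_1-T_2)$, and we obtain
\begin{equation}\label{glue}
\vol(M)=V_R(N_1,X)+V_R(N_2,X)+6\pi\log\Det(T_1-T_2).
\end{equation}
Finally, $2-C_{12}-C_{12}^{-1}=(C_1-C_2)^2$ has determinant $\Det(T_1-T_2)^4$. Theorem \ref{t2} is proved.
\end{proof}

\section{Renormalized volume as a squared distance}\label{s5}

In \S\ref{s51} we establish the triangle inequality. In \S\ref{s52} we compare $V_R$ with the Weil--Petersson metric.

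\subsection{The triangle inequality}\label{s51}

Set $\phi(x)=\sqrt{\log\cosh x}$. By \eqref{D} and \eqref{qf},
\begin{equation}\label{spec}
V_R(X,Y)=3\pi\Tr\phi\big(\tfrac12\log A\big)^2 .
\end{equation}
So $V_R$ is symmetric and nonnegative, and it vanishes on the diagonal. At any zero of $V_R$ the derivative vanishes. By (V3) we then have $\mathcal Sf=0$, so the group is Fuchsian and $X=Y$.

The function $x^{-1}\tanh x$ decreases on $(0,\infty)$. Consequently
\begin{equation}\label{concave}
u\longmapsto\log\cosh\sqrt u\quad\text{is concave on }[0,\infty).
\end{equation}
It follows that $\phi(x)/x$ decreases on $(0,\infty)$. Since $\phi$ is even and increases on $[0,\infty)$, we have $\phi(x+y)\leqslant\phi(x)+\phi(y)$ for all real $x,y$. Also $\phi^2$ is convex.

Let $X,Y,X'\in\mathcal T(S)$, and write $g_X=g_{X'}(A_1\cdot,\cdot)$ and $g_Y=g_{X'}(A_2\cdot,\cdot)$. The operator $A=A_1^{-1}A_2$ is conjugate to $|A_2^{1/2}A_1^{-1/2}|^2$. We apply Lemma \ref{app2} to $A_2^{1/2}$ and $A_1^{-1/2}$. By \eqref{spec}, this gives
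\begin{equation}
\sqrt{V_R(X,Y)}\leqslant\sqrt{V_R(X,X')}+\sqrt{V_R(X',Y)} .
\end{equation}
Thus $\sqrt{V_R}$ is a distance.

\subsection{Weil--Petersson estimates and a proof of Theorem \ref{t4}}\label{s52}

Let $X_t$ be a smooth path in $\mathcal T(S)$ whose velocity at $t=0$ is the harmonic Beltrami differential $\mu$. Since $V_R$ is smooth, nonnegative and zero on the diagonal, the quadratic part of $V_R(X_u,X_t)$ at the origin is $q\,(u-t)^2$ for some $q\geqslant0$.

By the Ahlfors--Weill formula \cite{AW}, the Schwarzian derivative on the side $X_0$ of the quasi-Fuchsian manifold $(X_0,X_t)$ is $-2t(1-|z|^2)^{-2}\bar\mu+o(t)$. By (V3), the derivative of $V_R(X_u,X_t)$ at $u=0$ is then $-\frac t2\|\mu\|_\WP^2+o(t)$. Hence
\begin{equation}\label{hess}
V_R(X_0,X_t)=\tfrac14t^2\|\mu\|_\WP^2+o(t^2).
\end{equation}
This is the known formula for the Hessian (cf.\ \cite{KS}). It shows that the constant $\frac14$ in \eqref{e4} cannot be lowered.

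Set $\delta(X,Y)=\big(\Tr(\frac12\log A)^2\big)^{1/2}$. By Lemma \ref{app2} with the function $|x|$, it satisfies the triangle inequality. Near the diagonal, $\|\log A\|$ is small, and \eqref{spec} gives $V_R\sim\frac{3\pi}2\delta^2$. By \eqref{hess},
\[
\delta(X_0,X_t)=(6\pi)^{-1/2}|t|\,\|\mu\|_\WP+o(t).
\]
Integrating along paths, we get $\delta\leqslant(6\pi)^{-1/2}d_\WP$. Since $\dim H=|\chi(S)|$, Jensen's inequality and \eqref{concave} give
\[
V_R(X,Y)\leqslant3\pi|\chi(S)|\log\cosh\frac{\delta(X,Y)}{\sqrt{|\chi(S)|}} .
\]
This proves the first inequality in \eqref{e4}. The second follows from $\log\cosh x\leqslant x^2/2$.

Finally, cut $M_{\psi^n}$ along two fibers and put the structure $X$ on both. The two pieces have renormalized volumes $0$ and $V_R(X,\psi^nX)$. In \eqref{glue} we have $\|T_1-T_2\|\leqslant2$, on a module of dimension $|\chi(S)|$. Using \eqref{e4} and $\log\cosh x\leqslant|x|$, we obtain
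\[
n\vol(M_\psi)\leqslant n\sqrt{3\pi|\chi(S)|/2}\;d_\WP(X,\psi X)+6\pi|\chi(S)|\log2 .
\]
Letting $n\to\infty$ gives \eqref{e4b}. Theorem \ref{t4} is proved.\qed

\section{Appendix}

In the two lemmas below, all operators act on a Hilbert module of finite dimension $d>0$.

\begin{lemma}\label{app1}
Let $K$ be an operator with $\Tr K^n=0$ for all $n\geqslant1$. Assume that there is $c>0$ such that $1+tK$ is bounded below by $c(1-t)$ for $0\leqslant t<1$. Then $\Det(1+K)=1$.
\end{lemma}

\begin{proof}
For $0\leqslant t<1$, the image of $1+tK$ is closed and has dimension $d$. So $1+tK$ is invertible. The function $\log\Det(1+tK)$ is real analytic on $[0,1)$, and its derivative is $\re\Tr K(1+tK)^{-1}$. This derivative vanishes near $0$ by the assumption on the traces. Hence $\Det(1+tK)=1$ on $[0,1)$.

Upper semicontinuity gives $\Det(1+K)\geqslant1$. In particular $1+K$ is injective, so it has dense image.

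For the opposite inequality, set
\[
R_t=(1+tK)^{-1}(1+K)=1+(1-t)(1+tK)^{-1}K .
\]
These operators are uniformly bounded, and $(R_t-1)(1+K)=(1-t)KR_t$ tends to $0$ in norm as $t\to1$. Therefore $R_t\to1$ strongly, and $\Tr R_t^*R_t\to d$. Since $\Det R_t=\Det(1+K)$, inequality \eqref{jensen} gives $\Det(1+K)\leqslant1$. Lemma \ref{app1} is proved.
\end{proof}

The next proof follows the method of \cite{Sr}.

\begin{lemma}\label{app2}
Let $\phi:\mathbb R\to[0,\infty)$ be subadditive, with $\phi^2$ convex. For an invertible operator $T$, set $\Phi(T)=\big(\Tr\phi(\log|T|)^2\big)^{1/2}$. Then
\[
\Phi(T_1T_2)\leqslant\Phi(T_1)+\Phi(T_2).
\]
\end{lemma}

\begin{proof}
Let $\lambda_1,\lambda_2,\lambda$ be the decreasing functions on $[0,d]$ whose distributions are the spectral distributions of $\log|T_1|$, $\log|T_2|$ and $\log|T_1T_2|$. By Fack and Kosaki \cite[Theorem 4.2]{FK},
\[
\int_0^u\lambda\leqslant\int_0^u(\lambda_1+\lambda_2)\qquad\text{for }0\leqslant u\leqslant d .
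\]
Equality holds at $u=d$, because the determinant is multiplicative. The Hardy--Littlewood--P\'olya inequality for the convex function $\phi^2$ gives
\[
\int_0^d\phi(\lambda)^2\leqslant\int_0^d\phi(\lambda_1+\lambda_2)^2\leqslant\int_0^d\big(\phi(\lambda_1)+\phi(\lambda_2)\big)^2 .
\]
Lemma \ref{app2} now follows from Minkowski's inequality.
\end{proof}

\end{document}
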